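# An intrinsic characterization of Cuntz–Krieger algebras and unital graph C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize unital graph C\*-algebras, and Cuntz–Krieger algebras, among all unital C\*-algebras. The conditions concern the primitive ideal space, finitely many subquotients, and boundary maps in K-theory. Neither pure infiniteness nor real rank zero is assumed. As a consequence we prove the extension conjecture of Eilers, Gabe, Katsura, Ruiz and Tomforde. The main tool is a lifting theorem for ideal-related KK-equivalences between algebras having both finite and infinite subquotients.

## 1. Introduction

C\*-algebras other than multiplier and corona algebras are separable, and graphs are countable. In $C^*(E)$ we have $s_e^*s_e=p_{r(e)}$ and $s_es_e^*\le p_{s(e)}$. Sinks and infinite emitters are *singular*, and all other vertices are *regular*. A *Cuntz–Krieger algebra* is the algebra of a finite graph without sinks [AR].

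### Previous results

Arklint, Bentmann and Katsura [ABK1, Theorem 1.1] characterized the purely infinite Cuntz–Krieger algebras whose primitive ideal space is an accordion space. Bentmann [Be] removed the restriction on the space. Thus there are no purely infinite "phantom" Cuntz–Krieger algebras in the sense of [Ar]. Both results rest on Kirchberg's classification of non-simple $\mathcal O_\infty$-stable algebras [Ki, Ga2].

Beyond the purely infinite case, two results mark the state of the art.

- Eilers, Restorff, Ruiz and Sørensen [ERRS] classified all unital graph algebras. Their theorem applies only when both algebras are already known to be graph algebras. They ask whether phantom unital graph algebras exist, and conjecture that they do not, at least in real rank zero [ERRS, §1.3].
- Eilers, Gabe, Katsura, Ruiz and Tomforde [EGKRT] determined when an extension of two *simple* graph algebras is a graph algebra. They conjectured the answer for unital graph algebras with finitely many ideals [EGKRT, §1].

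### New results

Give a finite poset $X$ the topology whose open sets are the down-sets. (This order is opposite to the one in [ABK1].) A *C\*-algebra over $X$* is a C\*-algebra $A$ with a continuous map $\rho\colon\operatorname{Prim}A\to X$. Open sets $U$ give ideals $A(U)$, and locally closed sets $Y$ give subquotients $A(Y)$. We write
$$A_x,\quad A_{\le x},\quad A_{<x},\quad A_{\ge x},\quad A_{>x}$$
for the subquotients belonging to $\{x\}$, $\{y:y\le x\}$, and so on.

**Definition.** The map $\rho$ is a *stratification* if it is surjective and $P\subseteq Q$ whenever $\rho(P)<\rho(Q)$. The algebras $A_x$ are the *strata*.

An algebra with finitely many ideals is stratified by the identity map of $(\operatorname{Prim}A,\subseteq)$. Its strata are its simple subquotients.

**Theorem A.** *A unital C\*-algebra $A$ is isomorphic to a graph C\*-algebra if and only if it has a stratification such that the following hold for every $x$.*

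- **(G1)** *$A_x$ is stably isomorphic to $\mathbb C$, to $C(\mathbb T)$, or to a UCT Kirchberg algebra with finitely generated K-theory, free $K_1$, and $\operatorname{rank}K_1\le\operatorname{rank}K_0$.*
- **(G2)** *The exponential map $K_0(A_x)\to K_1(A_{<x})$ vanishes.*
- **(G3)** *If $A_x$ is stably isomorphic to $C(\mathbb T)$, then the index map $K_1(A_x)\to K_0(A_{<x})$ sends one of the two generators to the class of a full projection of $A_{<x}\otimes\mathbb K$.*

*It is isomorphic to a Cuntz–Krieger algebra if and only if, in addition, $\operatorname{rank}K_0(A_x)=\operatorname{rank}K_1(A_x)$ for all $x$.*

The zero projection counts as full in the zero algebra. The stratification in Theorem A is unique (Lemma 2.1).

**Corollary 1.** *A unital C\*-algebra with finitely many ideals is a graph algebra if and only if it has real rank zero and each simple subquotient is elementary or is a Kirchberg algebra as in (G1).*

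This confirms the real-rank-zero conjecture of [ERRS], where "phantom" is read as in [Ar] but with these simple subquotients allowed. Requiring also the rank equalities recovers the theorems of [ABK1] and [Be] quoted above.

**Corollary 2** (the conjecture of [EGKRT]). *Let $C^*(E_1)$ and $C^*(E_3)$ be unital graph algebras with finitely many ideals, and let*
$$0\to C^*(E_1)\otimes\mathbb K\to A\to C^*(E_3)\to0$$
*be a unital extension. Then $A$ is a graph algebra if and only if the exponential map $K_0(C^*(E_3))\to K_1(C^*(E_1))$ vanishes.*

Theorem A rests on two classification theorems that do not presuppose a graph.

**Theorem B.** *Let $A$ and $B$ be stable and stratified over $X$. Suppose that each stratum is $\mathbb K$, $C(\mathbb T)\otimes\mathbb K$, or a Kirchberg algebra. An invertible $\alpha\in KK(X;A,B)$ is the class of an equivariant isomorphism if and only if it induces an order isomorphism $K_0(A_x)\to K_0(B_x)$ for every $x$.*

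When all strata are Kirchberg algebras, this is Kirchberg's theorem for finite $X$. Our proof uses classification only for simple algebras.

Restorff's *reduced filtered K-theory* $FK_{\mathcal R}(A)$ (see [ABK1, §6]) consists of the groups and maps
$$K_1(A_x)\xrightarrow{\delta}K_0(A_{<x})\to K_0(A_{\le x}),\qquad K_0(A_{\le y})\to K_0(A_{<x})\quad(y<x).$$
A morphism is a family of homomorphisms commuting with these maps. Under (G2), $K_0(A_x)$ is the cokernel of $K_0(A_{<x})\to K_0(A_{\le x})$, so morphisms also act on $K_0(A_x)$.

**Theorem C.** *Let $A$ and $B$ be as in Theorem B. Suppose that they satisfy (G2), and that all strata satisfy the UCT and have free $K_1$. Then every isomorphism $FK_{\mathcal R}(A)\to FK_{\mathcal R}(B)$ that induces order isomorphisms $K_0(A_x)\to K_0(B_x)$ comes from an equivariant isomorphism $A\to B$.*

Theorem C does not require finitely generated K-theory. It therefore also gives the following result, proved for accordion spaces in [ABK1, Corollary 10.1].

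**Corollary 3.** *A stable C\*-algebra with finitely many ideals is a purely infinite graph algebra if and only if it has real rank zero and its simple subquotients are UCT Kirchberg algebras with free $K_1$. These algebras are classified by their primitive ideal space and $FK_{\mathcal R}$.*

Bentmann and Meyer [BM] classified purely infinite graph algebras with finitely many ideals by a different invariant, which includes an obstruction class.

## 2. Algebras over finite posets

**Lemma 2.1.** *Up to an isomorphism of posets, a C\*-algebra has at most one stratification in which every $\operatorname{Prim}A_x$ is a point or a circle.*

*Proof.* By continuity, $P\subseteq Q$ implies $\rho(P)\le\rho(Q)$. The fibres of $\rho$ are Hausdorff, so $P\subsetneq Q$ if and only if $\rho(P)<\rho(Q)$. Hence the height of $P$ in $(\operatorname{Prim}A,\subseteq)$ equals the height of $\rho(P)$.

The primitive ideals of a given height thus form the preimage of an antichain, and an antichain is discrete. The connected components of this preimage are therefore fibres of $\rho$. So $\operatorname{Prim}A$ determines the fibres, and inclusion determines their order. ∎

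We compose KK-classes from right to left. Let $i_xD$ denote an algebra $D$ placed over the point $x$. We use the following facts from [MN, §3].

**(K1)** $KK(X)$ is triangulated. An extension with an equivariant completely positive contractive section gives an exact triangle.

**(K2)** For locally closed $Y$, restriction $\alpha\mapsto\alpha(Y)$ and extension $KK(Y)\to KK(X)$ are exact functors. We suppress the latter from the notation. For closed $Y$, the quotient map $A\to A(Y)$ is natural on $KK(X)$. We write $\alpha_x$, $\alpha_{\le x}$, etc. for the induced ordinary KK-classes.

**(K3)** The maps $\alpha\mapsto\alpha_{\le x}$ and $\alpha\mapsto\alpha_{\ge x}$ give isomorphisms
$$KK(X;i_xD,B)\cong KK(D,B_{\le x}),\qquad KK(X;A,i_xD)\cong KK(A_{\ge x},D).$$
In particular, $i_x$ is fully faithful.

We also need the usual formula for Cuntz pairs.

**(K4)** Let $f,g\colon A\to B$ be equivariant homomorphisms whose difference takes values in $I=B(U)$, and let $\iota\colon I\to B$ be the inclusion. Then $[f,g]\in KK(X;A,I)$ satisfies $\iota[f,g]=[f]-[g]$.

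Indeed, take two oppositely graded copies of the Hilbert module $\{\xi\in C([0,1],B):\xi(0)\in I\}$, with the action $f\oplus g$ and the flip operator. This is an equivariant homotopy between the two sides.

Now let $A$ be nuclear. If $x$ is maximal, a Choi–Effros section $A_x\to A_{\le x}\subseteq A$ is equivariant. So there is an exact triangle
$$A(X\setminus\{x\})\to A\to i_xA_x. \tag{2.1}$$

For any $x$, let $\tau_x^A\colon A_{>x}\to M(A_x)/A_x$ be the Busby map of
$$0\to A_x\to A_{\ge x}\to A_{>x}\to0 .$$
Suppose $x$ is minimal. Put $I=A_x$ and $Q=A/I$, and write $b\mapsto\bar b$ for the quotient map $Q\to A_{>x}$. The kernel of $A\to A_{\ge x}$ annihilates $I$, so
$$A=\{(b,m)\in Q\oplus M(I):\tau_x^A(\bar b)=m+I\}. \tag{2.2}$$
If an open set $U$ contains $x$, then $A(U)$ is the preimage of $Q(U)$. Otherwise $A(U)=\{(b,0):b\in Q(U)\}$, and $\bar b=0$ for these $b$.

A completely positive contractive lift $\ell$ of $\tau_x^A$ therefore gives an equivariant section $b\mapsto(b,\ell(\bar b))$. So there is an exact triangle
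$$I\xrightarrow{\iota}A\xrightarrow{\pi}Q. \tag{2.3}$$

**Lemma 2.2.** *Let $A$ and $B$ be nuclear, and let $\alpha\in KK(X;A,B)$.*

1. *If $x$ is minimal, then $\alpha_x[\tau_x^A]=[\tau_x^B]\alpha_{>x}$ in $KK^1(A_{>x},B_x)$.*
2. *If every $\alpha_y$ is invertible, then so is $\alpha$.*

*Proof.* Let $x$ be minimal. By (K2), $\alpha$ and $\alpha(X\setminus\{x\})$ commute with the quotient maps. They therefore extend to a morphism between the triangles (2.3) for $A$ and $B$. Its component $\xi$ on the ideals satisfies $\iota\xi=\alpha\iota$, so $\xi=i_x\alpha_x$. Restricting this morphism of triangles to $\{y:y\ge x\}$ proves (1). The five lemma and induction on $|X|$ prove (2). ∎

## 3. Lifting equivalences

Let $I$ be stable. A Busby map $\tau\colon D\to M(I)/I$ is *absorbing* if, for every homomorphism $\sigma\colon D\to M(I)$, the Cuntz sum of $\tau$ and $\sigma$ mod $I$ is conjugate to $\tau$ by a unitary in $M(I)$. For nuclear $D$, two absorbing Busby maps with the same class in $KK^1(D,I)$ are conjugate by a unitary in $M(I)$ [Bl, §§15, 17].

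**Lemma 3.1.** *If $A$ is as in Theorem B, then every $\tau_x^A$ is absorbing.*

A related pure largeness result for algebras of finite graphs appears in [EFS, §5].

*Proof.* Put $I=A_x$, $C=A_{\ge x}$ and $D=A_{>x}$. We may assume $D\neq0$.

We use the Elliott–Kucerovsky theorem [EK, Theorem 6] in its unital form (compare [Ga1]). Since $D$ is nuclear, it says that $0\to I\to\tilde C\to\tilde D\to0$ absorbs every unital homomorphism $\tilde D\to M(I)$, provided that:

> For each $c\in\tilde C\setminus I$, the algebra $\overline{cIc^*}$ contains a stable subalgebra that is full in $I$.

Every homomorphism $D\to M(I)$ extends unitally to $\tilde D$, so it suffices to check this condition.

Let $\omega$ be an irreducible representation of $\tilde C$ that is nonzero on $I$. Since $A$ is stratified, $C\cap\ker\omega$ lies in every primitive ideal of $C$ containing $I$. Hence it lies in $I$. The image of $\ker\omega$ in $\tilde D$ is thus an ideal meeting $D$ trivially. But $D$ is stable, hence nonunital, hence essential in $\tilde D$. So $\ker\omega\subseteq I$, and therefore
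$$\omega(c)\notin\omega(I)\qquad\text{for all }c\in\tilde C\setminus I. \tag{3.1}$$

Suppose $I$ is a Kirchberg algebra. By (3.1), $\overline{cIc^*}$ is a nonzero hereditary subalgebra. It contains an infinite projection, and hence a copy of $\mathbb K$, which is full by simplicity.

Otherwise $I=C(Y)\otimes\mathbb K$, where $Y$ is a point or a circle. By (3.1), $c$ acts as a family $(c_t)_{t\in Y}$ of noncompact operators. The algebra $\overline{cIc^*}$ consists of the compact operators on the Hilbert module $\overline{c\,C(Y,\ell^2)}$. This module is a separable continuous field of infinite-dimensional Hilbert spaces over a finite-dimensional compact space. By the Dixmier–Douady theorem [Di, 10.8.7], it is trivial. So $\overline{cIc^*}$ is stable, and it is full because no $c_t$ vanishes. ∎

Rørdam [Rø] used absorption to classify extensions. To iterate that argument, we must control the $KK(X)$-class of the resulting isomorphism. The next lemma, which uses the idea behind Paschke duality, provides this control.

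**Lemma 3.2.** *Let $A$ be stable and nuclear over $X$. Let $x$ be minimal, and suppose that $\tau_x^A$ is absorbing. In the notation of (2.3), for every $\gamma\in KK(X;Q,I)$ there is an equivariant automorphism $\theta$ of $A$ with*
$$[\theta]=1+\iota\gamma\pi .$$

*Proof.* Put $D=A_{>x}$. By (K3), regard $\gamma$ as an element of $KK(D,I)$, and represent it by a Cuntz pair $\sigma_\pm\colon D\to M(I)$. On the Hilbert module $\ell^2(\mathbb Z)\otimes I\cong I$, put
$$\sigma=\bigoplus_{n<0}\sigma_+\oplus\bigoplus_{n\ge0}\sigma_- ,$$
and let $u$ be the forward bilateral shift. Then $u\sigma u^*$ and $\sigma$ differ only at $n=0$, where they equal $\sigma_+$ and $\sigma_-$ respectively. So $(u\sigma u^*,\sigma)$ is a Cuntz pair representing $\gamma$.

By absorption there are isometries $s_1,s_2\in M(I)$ with $s_1s_1^*+s_2s_2^*=1$ such that
$$s_1ms_1^*+s_2\sigma(\bar b)s_2^*-m\in I\qquad\text{for all }(b,m)\in A.$$
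The unitary $w=s_1s_1^*+s_2us_2^*$ therefore commutes with each such $m$ modulo $I$. Using (2.2), define an endomorphism $h$ and an automorphism $\theta$ of $A$ by
$$h(b,m)=(b,\,s_1ms_1^*+s_2\sigma(\bar b)s_2^*),\qquad\theta(b,m)=(b,\,wmw^*).$$
Both are equivariant, by the description of $A(U)$ following (2.2). We have
$$\theta h(b,m)=(b,\,s_1ms_1^*+s_2u\sigma(\bar b)u^*s_2^*).$$
Thus the Cuntz pair $(\theta h,h)$ is the sum of a degenerate pair and a pair representing $\gamma\pi$. By (K4), and since $\pi h=\pi$,
$$([\theta]-1)[h]=\iota\gamma\pi=\iota\gamma\pi[h].$$
The map $h$ induces the identity on $Q$ and conjugation by the isometry $s_1$ on $I$. So $[h]$ is invertible by Lemma 2.2(2), and we may cancel it. ∎

**Theorem 3.3.** *Let $A$ and $B$ be stable and nuclear over $X$, with all $\tau_x^A$ and $\tau_x^B$ absorbing. Let $\alpha\in KK(X;A,B)$. If each $\alpha_x$ is the class of an isomorphism $A_x\to B_x$, then $\alpha$ is the class of an equivariant isomorphism.*

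*Proof.* We use induction on $|X|$, the empty case being trivial. Choose a minimal $x$ and an isomorphism $\chi\colon A_x\to B_x$ of class $\alpha_x$. Passing to $A/A_x$ and $B/B_x$ does not change the Busby maps $\tau_y$ for $y\ne x$. By induction, $\alpha(X\setminus\{x\})$ is the class of an equivariant isomorphism $\varphi\colon A/A_x\to B/B_x$.

Extend $\chi$ to multiplier and corona algebras. The Busby maps $\chi\tau_x^A$ and $\tau_x^B\varphi_{>x}$ are absorbing, and they have the same class by Lemma 2.2(1). So some unitary $v\in M(B_x)$ conjugates the first to the second. Then
$$\psi(b,m)=(\varphi(b),\,v\chi(m)v^*)$$
defines an equivariant isomorphism $A\to B$.

The class $\beta=[\psi]^{-1}\alpha$ restricts to the identity both on $\{x\}$ and on $X\setminus\{x\}$. We now use the exact sequences of the triangle (2.3). Since $\pi(\beta-1)=0$, we have $\beta-1=\iota\eta$ for some $\eta\in KK(X;A,I)$. Restricting to $\{x\}$ gives $\eta_x=0$, so $\eta\iota=0$ by (K3). Hence $\eta=\gamma\pi$ for some $\gamma\in KK(X;Q,I)$.

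Lemma 3.2 gives an equivariant automorphism $\theta$ with $[\theta]=\beta$. Then $[\psi\theta]=\alpha$. ∎

**Proof of Theorem B.** Necessity is clear. The algebras are nuclear because their strata are. By Lemma 3.1 and Theorem 3.3, it remains to realize each $\alpha_x$ by an isomorphism.

Ordered K-theory distinguishes the three kinds of strata, so $A_x$ and $B_x$ are of the same kind. By the Kirchberg–Phillips theorem [Ph], every KK-equivalence between stable Kirchberg algebras is the class of an isomorphism. For $\mathbb K$, positivity forces $\alpha_x=1$. For $C(\mathbb T)\otimes\mathbb K$, the class $\alpha_x$ is determined by its action on K-theory, which is $1$ on $K_0$ and $\pm1$ on $K_1$. It is realized by the identity or by the reflection $z\mapsto\bar z$. ∎

## 4. Lifting reduced filtered K-theory

**Proposition 4.1.** *Let $A$ and $B$ be nuclear over $X$. Suppose that $A$ satisfies (G2), and that each $A_x$ satisfies the UCT and has free $K_1$. Then every morphism $\varphi\colon FK_{\mathcal R}(A)\to FK_{\mathcal R}(B)$ is induced by an element of $KK(X;A,B)$.*

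*Proof.* We first note that, for every open $U$,
$$\bigoplus_{y\in U}K_0(A_{\le y})\to K_0(A(U))\quad\text{is surjective.} \tag{4.1}$$
Indeed, let $y$ be maximal in $U$. The sequence $K_0(A(U\setminus\{y\}))\to K_0(A(U))\to K_0(A_y)$ is exact, and $K_0(A_{\le y})$ maps onto $K_0(A_y)$ by (G2). So (4.1) follows by induction on $|U|$.

We prove the proposition by induction on $|X|$. Choose a maximal $x$, and write the triangle (2.1) as $J\xrightarrow{\iota}A\xrightarrow{\pi}i_xA_x$. By induction there is $\alpha'\in KK(X;J,B(X\setminus\{x\}))$ inducing $\varphi$ at all $y\neq x$. By (4.1), it also induces $\varphi$ on $K_0(A_{<x})$. Let $g\in KK(X;J,B)$ be $\alpha'$ followed by the inclusion.

*Step 1: a presentation of $A$.* Choose a countable direct sum $P$ of copies of $\mathbb C$ and a class
$$p\in KK(P,A_{\le x})=KK(X;i_xP,A)$$
that maps $K_0(P)$ onto $K_0(A_{\le x})$. Complete $p_x$ to an exact triangle $R\to P\to A_x$ in $KK$. Then $R$ satisfies the UCT.

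By (G2), $p_x$ is surjective on $K_0$, so $K_1(R)=0$. The exact sequence $0\to K_1(A_x)\to K_0(R)\to K_0(P)$ shows that $K_0(R)$ is free. Hence
$$KK(X;i_xR,B)=\operatorname{Hom}(K_0(R),K_0(B_{\le x})), \tag{4.2}$$
and the same formula holds with $P$ in place of $R$.

Apply the octahedral axiom to the composite $J\to J\oplus i_xP\xrightarrow{(\iota,p)}A$. It identifies the cone of $(\iota,p)$ with the cone of $\pi p=i_xp_x$. We obtain an exact triangle
$$i_xR\xrightarrow{k}J\oplus i_xP\xrightarrow{(\iota,p)}A .$$

*Step 2: realizing $\varphi$ on $K_0$.* Let $f\in KK(X;i_xP,B)$ correspond to $\varphi p_*\colon K_0(P)\to K_0(B_{\le x})$. On $K_0$ of the parts over $\{y:y\le x\}$ we have $(g,f)_*=\varphi\circ(\iota,p)_*$. So $(g,f)k=0$ by (4.2).

Consequently there is $\alpha''\in KK(X;A,B)$ with $\alpha''\iota=g$ and $\alpha''p=f$. Since $p_*$ is surjective, $\alpha''$ induces $\varphi$ on every group of $FK_{\mathcal R}(A)$, except possibly on $K_1(A_x)$.

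*Step 3: correcting $K_1$.* Put $d=\varphi-K_1(\alpha''_x)\colon K_1(A_x)\to K_1(B_x)$. Both terms intertwine the index maps with the same map on $K_0(A_{<x})$, so $\delta d=0$. By exactness and freeness, $d$ lifts to a homomorphism $d'\colon K_1(A_x)\to K_1(B_{\le x})$.

By the UCT, choose $\eta\in KK(A_x,B_{\le x})=KK(X;i_xA_x,B)$ with $K_0(\eta)=0$ and $K_1(\eta)=d'$. The class $\eta\pi$ induces $d$ on $K_1(A_x)$ and zero on all other groups of $FK_{\mathcal R}(A)$. Hence $\alpha''+\eta\pi$ induces $\varphi$. ∎

**Proof of Theorem C.** Lift the given isomorphism to $\alpha\in KK(X;A,B)$ by Proposition 4.1. Each $K_*(\alpha_x)$ is bijective, so $\alpha_x$ is invertible by the UCT. Now apply Lemma 2.2(2) and Theorem B. ∎

## 5. The structure of unital graph algebras

A *loop* is an edge whose source and range agree. Call a graph *standard* if:

- it has finitely many vertices;
- every regular vertex supports a loop;
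- every infinite emitter emits either no edges or infinitely many edges to each vertex.

Similar normal forms are used in [ERRS]. We need to keep track of finitely many projections as well.

**Lemma 5.1.** *Let $F$ have finitely many vertices, and let $q_1,\dots,q_k$ be projections in $C^*(F)\otimes\mathbb K$. There are a standard graph $F'$ and an isomorphism $C^*(F)\otimes\mathbb K\cong C^*(F')\otimes\mathbb K$ under which each $q_i$ is equivalent to a finite direct sum of vertex projections. If $F$ has no singular vertices, neither has $F'$.*

*Proof.* By [HLMRT, Theorem 3.4 and Corollary 3.5], each $q_i$ is equivalent to a finite direct sum of vertex projections and projections
$$p_{w,T}=p_w-\sum_{e\in T}s_es_e^*,$$
where $w$ is an infinite emitter and $T\subseteq s^{-1}(w)$ is finite.

For each infinite emitter $w$, choose a finite nonempty set $T_w\subseteq s^{-1}(w)$. Require it to contain all the sets $T$ that occur at $w$, and all edges from $w$ to vertices receiving only finitely many edges from $w$.

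Out-split each $w$ along $T_w$ and its complement. This does not change the algebra [BP, Theorem 3.2]. It replaces $p_w$ by the two vertex projections $p_{w,T_w}$ and $p_w-p_{w,T_w}$. Since
$$p_{w,T}\sim p_{w,T_w}\oplus\bigoplus_{e\in T_w\setminus T}p_{r(e)},$$
every $q_i$ is now equivalent to a sum of vertex projections. The condition on infinite emitters also holds.

Suppose a regular vertex $v$ supports no loop. Then $p_v\sim\bigoplus_{s(f)=v}p_{r(f)}$ is equivalent to a sum of other vertex projections, so $1-p_v$ is full. Delete $v$, and replace each path $ef$ through $v$ by a single edge. This is the collapse move of [Sø, §5], or source removal if $v$ is a source.

The remaining generators, together with the products $s_es_f$, identify the algebra of the new graph with the corner cut out by $1-p_v$. By Brown's stable isomorphism theorem, we obtain a stable isomorphism preserving the equivalence classes of the remaining vertex projections.

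This move preserves the condition on infinite emitters and the regularity of the remaining vertices. It reduces the number of vertices, so repeating it yields a standard graph. ∎

Let $E$ be standard. Its *components* are the classes of mutually reachable vertices. They form a poset $X_E$, where $y\le x$ if there is a path from $x$ to $y$. Down-sets $U$ correspond to hereditary vertex sets $H_U$. All hereditary sets are saturated and have no breaking vertices.

Let $C^*(E)(U)$ be the ideal generated by $\{p_v:v\in H_U\}$. By [BHRS, §3], this defines a lattice isomorphism onto the gauge-invariant ideals, and $p_v\in C^*(E)(U)$ only if $v\in H_U$. So $C^*(E)$ is an algebra over $X_E$. Moreover, for locally closed $Y$, the algebra of the induced subgraph $E_Y$ is a full corner of $C^*(E)(Y)$. The two are equal when $Y$ is closed.

We also use the K-theory formula [DT]. The groups $K_1$ and $K_0$ of a graph algebra are the kernel and cokernel of
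$$\mathbb Z^{E^0_{\rm reg}}\to\mathbb Z^{E^0},\qquad v\mapsto\sum_{s(e)=v}r(e)-v, \tag{5.1}$$
and the class of $v$ in the cokernel is $[p_v]$.

**Proposition 5.2.** *If $E$ is standard, then $A=C^*(E)$ is stratified over $X_E$ and satisfies (G1)–(G3). Moreover, $\operatorname{rank}K_0(A_x)-\operatorname{rank}K_1(A_x)$ is the number of singular vertices of $E$ in $x$.*

*Proof.* A vertex of $x$ is regular in $E_x$ exactly when it is regular in $E$. The graph $E_x$ is a single vertex without edges, a single loop, or a strongly connected graph with edges that is not a cycle. Its algebra is accordingly $\mathbb C$, $C(\mathbb T)$, or a UCT Kirchberg algebra. Formula (5.1) gives (G1) and the rank formula. It also gives (G2), since vertex projections lift.

If $E_x$ is a single loop $e$ at $v$, the index map sends a generator to the class of
$$p_v-s_es_e^*=\sum_{s(f)=v,\ f\ne e}s_fs_f^*.$$
This projection is full in $A_{<x}$, which proves (G3).

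It remains to prove the stratification property. We argue directly; compare the description of the primitive ideal space in [HS2]. Let $\rho(P)<\rho(Q)=x$. Passing to $A_{\le x}$ and then to its full corner, we may assume that $x$ is the largest element. Put $I=A_{<x}$, so that $I\subseteq Q$ and $I\not\subseteq P$.

We show that every ideal $L\not\subseteq I$ contains $I$. This gives $P\subseteq I\subseteq Q$. It suffices to show that $p_w\in L$ whenever $w=r(f)$ for an edge $f$ leaving $x$, since these projections generate $I$.

Call a nonempty path an *exit path* if all its edges start in $x$ and its range lies outside $x$. The partial isometries $s_\mu$ of distinct exit paths have orthogonal ranges. The ideal $I$ is the closed span of the elements $s_\alpha s_\beta^*$ with $r(\alpha)=r(\beta)\notin x$. For each such element, $s_\alpha s_\beta^*s_\mu\neq0$ for at most one exit path $\mu$. Consequently:

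> $(\ast)$ Let $(y_n)$ be a bounded sequence of linear combinations of the $s_\mu$, where each exit path $\mu$ occurs for only finitely many $n$. Then $by_n\to0$ for all $b\in I$.

Suppose first that $A/I$ is simple. Then $1-b\in L$ for some $b\in I$. The vertex $s(f)$ either supports a loop or emits infinitely many edges to $w$. So there are infinitely many distinct exit paths $\mu_n$ with range $w$. By $(\ast)$, $s_{\mu_n}^*(1-b)s_{\mu_n}\to p_w$, and hence $p_w\in L$.

Otherwise $E_x$ is a single loop $e$, and $A=C^*(s_e)+I$. Choose $g+b\in L$, with $g\in C^*(s_e)$ and $b\in I$, whose image $\hat g\in C(\mathbb T)$ is nonzero at some point $z$. Put
$$y_n=n^{-1/2}\sum_{k=n+1}^{2n}\bar z^{\,k}s_e^ks_f .$$
Then $y_n^*y_n=p_w$ and $\|s_ey_n-zy_n\|=\sqrt{2/n}$. Multiplying by $s_e^*$ shows that also $s_e^*y_n-\bar zy_n\to0$. Approximating $g$ by \*-polynomials in $s_e$, we get $gy_n-\hat g(z)y_n\to0$. By $(\ast)$,
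$$y_n^*(g+b)y_n\to\hat g(z)p_w ,$$
so again $p_w\in L$. ∎

## 6. Constructing the graph

We attach one component at a time. Encoding an extension class by the edges between components is an idea of Cuntz [Cu], developed further in [EKTW] and [Be].

**Proposition 6.1.** *Let $A$ be stable and stratified over $X$, and suppose that (G1)–(G3) hold. Then $A\cong C^*(E)\otimes\mathbb K$ for a standard graph $E$.*

*Proof.* We use induction on $|X|$, starting with the zero algebra and the empty graph. Choose a maximal $x$, and put $J=A(X\setminus\{x\})$ and $I=A_{<x}$. The induction hypothesis applies to both $J$ and $I$. In particular, $I$ has a full projection $q$.

*Step 1: a graph $G$ with $A_x\cong C^*(G)\otimes\mathbb K$.* If $A_x\cong\mathbb K$, take one vertex and no edges. If $A_x\cong C(\mathbb T)\otimes\mathbb K$, take a single loop.

In the Kirchberg case, write
$$K_0(A_x)=\mathbb Z^{r_0}\oplus\bigoplus_{i=1}^k\mathbb Z/d_i,\qquad K_1(A_x)=\mathbb Z^{r_1},$$
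with $d_i\ge2$. Put $m=1+k+r_1$ and $n=1+k+r_0$, so that $m\le n$. Start with the $m\times n$ diagonal matrix with diagonal $(1,d_1,\dots,d_k,0,\dots,0)$. Add its first column to all other columns, and then its first row to all other rows. The resulting matrix $M$ has strictly positive entries.

Let $G$ have vertices $1,\dots,n$. Draw $M_{ij}+\delta_{ij}$ edges from $i$ to $j$ when $i\le m$, and infinitely many when $i>m$. By (5.1) and the Kirchberg–Phillips theorem, $A_x\cong C^*(G)\otimes\mathbb K$. Every regular vertex $v$ of this graph emits $\deg v\ge2$ edges.

In all three cases, fix such an identification. Let $V$ be the vertex set of $G$ and $V_{\rm reg}$ its set of regular vertices.

*Step 2: the extension class.* Let $\varepsilon\in KK^1(C^*(G),I)$ be the class of $0\to I\to A_{\le x}\to A_x\to0$. Let $t$ be the class of the Toeplitz extension
$$0\to\mathcal K_G\to\mathcal T_G\to C^*(G)\to0 .$$
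The ideal $\mathcal K_G$ is a direct sum of elementary algebras indexed by $V_{\rm reg}$, with minimal projections $p_v-\sum_{s(e)=v}s_es_e^*$. The inclusion $\mathbb C^V\to\mathcal T_G$ is a KK-equivalence [Pi, Theorem 4.4]. (Both statements are trivial if $G$ has no edges.)

Applying $KK^*(-,I)$ gives an exact sequence
$$K_0(I)^V\xrightarrow{\Delta}K_0(I)^{V_{\rm reg}}\xrightarrow{c\mapsto ct}KK^1(C^*(G),I)\to K_1(I)^V .$$
Here we identify $KK(\mathcal K_G,I)$ with $K_0(I)^{V_{\rm reg}}$, and
$$(\Delta f)(v)=f(v)-\sum_{s(e)=v}f(r(e)).$$
The last map sends $\varepsilon$ to the values of the exponential map on the classes $[p_v]$. These vanish by (G2). Hence $\varepsilon=ct$ for some $c$.

*Step 3: positivity.* We arrange that each $c(v)$ is the class of a full projection $q_v\in I$. If $G$ has no edges, there is nothing to do.

Suppose $G$ is a loop at $v$. Then $t$ induces an isomorphism $K_1(C(\mathbb T))\to K_0(\mathcal K_G)$. So $c(v)$ is the image of a generator of $K_1(A_x)$ under the index map. Composing the identification in Step 1 with $z\mapsto\bar z$ replaces this generator by its negative. By (G3), one of the two choices works.

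In the Kirchberg case we use the full projection $q$. For some $N\geq 0$, we can write $c(v)=[a_v]-N[q]$ for all $v\in V_{\rm reg}$, with projections $a_v\in I$. Replace $c$ by $c+\Delta f$, where $f$ is constantly $-(N+1)[q]$. This leaves $ct$ unchanged, and now
$$c(v)=[a_v]+\bigl((\deg v-1)(N+1)-N\bigr)[q].$$
The coefficient of $[q]$ is at least $1$, so $c(v)$ is the class of a full projection.

*Step 4: the graph $E$.* By induction and Lemma 5.1, identify $J$ with $C^*(F)\otimes\mathbb K$ for a standard graph $F$, in such a way that
$$q_v\sim\bigoplus_{w\in F^0}p_w^{\oplus n(v,w)}\qquad(v\in V_{\rm reg})$$
for integers $n(v,w)\ge0$. By Proposition 5.2 and Lemma 2.1, we may identify $X_F$ with $X\setminus\{x\}$ so that this isomorphism is equivariant.

Let $H\subseteq F^0$ be the hereditary set corresponding to $I$. Since $q_v$ is full in $I$, the set $\{w:n(v,w)>0\}$ has hereditary closure $H$.

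Form $E$ from the disjoint union of $F$ and $G$ by adding:

- $n(v,w)$ edges from $v$ to $w$, for $v\in V_{\rm reg}$ and $w\in H$;
- infinitely many edges from $v$ to $w$, for $v\in V\setminus V_{\rm reg}$ and $w\in H$.

The graph $E$ is standard. Its components are those of $F$ together with $V$. The vertices of $F$ reachable from $V$ are exactly those of $H$. So $X_E=X$. By Proposition 5.2, the algebra $B=C^*(E)\otimes\mathbb K$ is stratified over $X$ and satisfies (G1)–(G3).

*Step 5: comparison of $A$ and $B$.* We have $B_x=C^*(G)\otimes\mathbb K=A_x$. The inclusion of $C^*(F)$ gives an equivariant homomorphism $\lambda\colon J\to B(X\setminus\{x\})$. It embeds each subquotient as a full corner, and so induces KK-equivalences that preserve the order on $K_0$.

The generators of $C^*(E)$ belonging to $G$ define a homomorphism $\mathcal T_G\to C^*(E)_{\le x}$ inducing the identity on $C^*(G)$. It sends the minimal projection of $\mathcal K_G$ at $v$ to
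$$\sum_{s(f)=v,\ r(f)\in H}s_fs_f^*,$$
whose class is $\sum_w n(v,w)[p_w]=\lambda_*c(v)$. By naturality, the extension $0\to B_{<x}\to B_{\le x}\to B_x\to0$ therefore has class
$$[\lambda_{<x}]\,ct=[\lambda_{<x}]\,\varepsilon .$$

Thus $[\lambda_{<x}]$ and the identity of $A_x$ extend to a morphism between the two extension triangles in $KK$. Its middle component $\mu\in KK(A_{\le x},B_{\le x})$ is invertible by the five lemma.

Since $x$ is maximal, no map in $FK_{\mathcal R}(A)$ starts at $K_0(A_{\le x})$. Hence $K_0(\mu)$, the identity of $K_1(A_x)$, and the maps induced by $\lambda$ form an isomorphism $FK_{\mathcal R}(A)\to FK_{\mathcal R}(B)$. It induces order isomorphisms on $K_0$ of all strata. Theorem C gives $A\cong B$. ∎

## 7. Proofs of Theorem A and the corollaries

**Proof of Theorem A.** The conditions are invariant under stable isomorphism. A unital graph algebra comes from a graph with finitely many vertices. So Lemma 5.1 and Proposition 5.2 prove necessity, including the rank equalities for Cuntz–Krieger algebras.

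Conversely, Proposition 6.1 gives $A\otimes\mathbb K\cong C^*(E)\otimes\mathbb K$ with $E$ standard. By [AGR, Theorem 6.1], an algebra that has an approximate unit of projections and is stably isomorphic to a unital graph algebra is itself a graph algebra. This applies to the unital algebra $A$.

Suppose the rank equalities hold as well. Then $E$ has no singular vertices, by Lemma 2.1 and Proposition 5.2. So $C^*(E)$ is a Cuntz–Krieger algebra. By [AR], a unital algebra stably isomorphic to a Cuntz–Krieger algebra is itself one. ∎

We use two further standard facts.

- A graph algebra with finitely many ideals satisfies Condition (K) and has real rank zero [HS1]. Its simple subquotients are stably isomorphic to graph algebras [BHRS].
- An extension has real rank zero if and only if its ideal and quotient have real rank zero and its exponential map vanishes [LR, Proposition 4].

In particular, real rank zero implies (G2).

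**Proof of Corollary 1.** Necessity follows from Theorem A and the first fact, since a finite primitive ideal space contains no circle. For sufficiency, use the identity stratification. Condition (G1) is assumed, (G2) follows from real rank zero, and (G3) is vacuous. ∎

**Proof of Corollary 2.** The algebra $A$ has finitely many ideals. Its simple subquotients are those of the ideal and those of the quotient, so they are as in Corollary 1. Hence $A$ is a graph algebra if and only if it has real rank zero. By the two facts above, this holds if and only if the exponential map vanishes. ∎

**Proof of Corollary 3.** Necessity follows from the first fact and (5.1).

Conversely, let $A$ satisfy the stated conditions. By [ABK1, Corollary 7.16], which rests on the range theorem of [ABK2], real rank zero and freeness of the groups $K_1(A_x)$ yield a purely infinite graph algebra $C^*(E)$ with the same primitive ideal space and $FK_{\mathcal R}(C^*(E))\cong FK_{\mathcal R}(A)$. The order condition in Theorem C is automatic for Kirchberg strata. So $A\cong C^*(E)\otimes\mathbb K$, and the stabilization of a graph algebra is a graph algebra (see [ABK1, §10]). The classification statement is a special case of Theorem C. ∎

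## References

[Ar] S. Arklint, *Do phantom Cuntz–Krieger algebras exist?*, arXiv:1210.6515.

[ABK1] S. Arklint, R. Bentmann, T. Katsura, *Reduction of filtered K-theory and a characterization of Cuntz–Krieger algebras*, arXiv:1301.7223.

[ABK2] S. Arklint, R. Bentmann, T. Katsura, *The K-theoretical range of Cuntz–Krieger algebras*, arXiv:1309.7162.

[AGR] S. Arklint, J. Gabe, E. Ruiz, *Hereditary C\*-subalgebras of graph C\*-algebras*, arXiv:1604.03085.

[AR] S. Arklint, E. Ruiz, *Corners of Cuntz–Krieger algebras*, Trans. Amer. Math. Soc. 367 (2015).

[BHRS] T. Bates, J. H. Hong, I. Raeburn, W. Szymański, *The ideal structure of the C\*-algebras of infinite graphs*, Illinois J. Math. 46 (2002).

[BP] T. Bates, D. Pask, *Flow equivalence of graph algebras*, Ergodic Theory Dynam. Systems 24 (2004).

[Be] R. Bentmann, *Extensions of Cuntz–Krieger algebras*, arXiv:1511.09463.

[BM] R. Bentmann, R. Meyer, *A more general method to classify up to equivariant KK-equivalence*, arXiv:1405.6512.

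[Bl] B. Blackadar, *K-Theory for Operator Algebras*, 2nd ed., Cambridge University Press, 1998.

[Cu] J. Cuntz, *A class of C\*-algebras and topological Markov chains II*, Invent. Math. 63 (1981).

[Di] J. Dixmier, *C\*-Algebras*, North-Holland, 1977.

[DT] D. Drinen, M. Tomforde, *Computing K-theory and Ext for graph C\*-algebras*, Illinois J. Math. 46 (2002).

[EGKRT] S. Eilers, J. Gabe, T. Katsura, E. Ruiz, M. Tomforde, *The extension problem for graph C\*-algebras*, arXiv:1810.12147.

[EKTW] S. Eilers, T. Katsura, M. Tomforde, J. West, *The ranges of K-theoretic invariants for nonsimple graph algebras*, arXiv:1202.1989.

[ERRS] S. Eilers, G. Restorff, E. Ruiz, A. Sørensen, *The complete classification of unital graph C\*-algebras: geometric and strong*, arXiv:1611.07120.

[EK] G. Elliott, D. Kucerovsky, *An abstract Voiculescu–Brown–Douglas–Fillmore absorption theorem*, Pacific J. Math. 198 (2001).

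[EFS] S. Evington, G. Faurot, C. Schafhauser, *The nuclear dimension of extensions and graph C\*-algebras*, arXiv:2611.03082.

[Ga1] J. Gabe, *A note on nonunital absorbing extensions*, Pacific J. Math. 284 (2016).

[Ga2] J. Gabe, *Classification of $\mathcal O_\infty$-stable C\*-algebras*, arXiv:1910.06504.

[HLMRT] D. Hay, M. Loving, M. Montgomery, E. Ruiz, K. Todd, *Non-stable K-theory for Leavitt path algebras*, Rocky Mountain J. Math. 44 (2014).

[HS1] J. H. Hong, W. Szymański, *Purely infinite Cuntz–Krieger algebras of directed graphs*, Bull. London Math. Soc. 35 (2003).

[HS2] J. H. Hong, W. Szymański, *The primitive ideal space of the C\*-algebras of infinite graphs*, arXiv:math/0211162.

[Ki] E. Kirchberg, *Das nicht-kommutative Michael-Auswahlprinzip und die Klassifikation nicht-einfacher Algebren*, in: C\*-Algebras (Münster, 1999), Springer, 2000.

[LR] H. Lin, M. Rørdam, *Extensions of inductive limits of circle algebras*, J. London Math. Soc. 51 (1995).

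[MN] R. Meyer, R. Nest, *C\*-algebras over topological spaces: the bootstrap class*, Münster J. Math. 2 (2009).

[Ph] N. C. Phillips, *A classification theorem for nuclear purely infinite simple C\*-algebras*, Doc. Math. 5 (2000).

[Pi] M. Pimsner, *A class of C\*-algebras generalizing both Cuntz–Krieger algebras and crossed products by $\mathbb Z$*, Fields Inst. Commun. 12 (1997).

[Rø] M. Rørdam, *Classification of extensions of certain C\*-algebras by their six term exact sequences in K-theory*, Math. Ann. 308 (1997).

[Sø] A. Sørensen, *Geometric classification of simple graph algebras*, Ergodic Theory Dynam. Systems 33 (2013).
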